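\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ot}{\otimes}
\newcommand{\Ut}{\tilde{U}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\KC}{KC}
\DeclareMathOperator{\KH}{KH}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title{Kato's conjecture over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
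K.~Kato conjectured that the local-global principle for division algebras over a global function field extends to smooth proper varieties of every dimension over a finite field. This is known for torsion prime to the characteristic $p$. For $p$-torsion it is known in degrees at most $4$, or assuming resolution of singularities. We prove the conjecture unconditionally, by identifying the Kato homology of an arbitrary variety with the homology of its space of valuations. We give applications to zero-cycles and to Pfister forms in characteristic $2$.
\end{abstract}
\maketitle

\section{Introduction}

Kazuya Kato \cite{Ka86} attached to each scheme $X$ of finite type over a finite field of characteristic $p$, and to each integer $n \ge 1$, a complex $\KC(X, \Z/n)$:
\[
\cdots \ra \bigoplus_{x \in X_{(a)}} H^{a+1}(\kappa(x), \Z/n(a)) \ra \cdots \ra \bigoplus_{x \in X_{(0)}} H^{1}(\kappa(x), \Z/n).
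\]
The sum over the set $X_{(a)}$ of points of dimension $a$ sits in degree $a$, and the arrows are residue maps. Write $\KH_a(X, \Z/n)$ for the homology. His Conjecture 0.3 says:
\begin{equation}\label{conj}
\parbox{4.1in}{\emph{If $X$ is smooth, proper, and connected, then $\KH_a(X, \Z/n)$ is zero for $a > 0$ and is $\Z/n$ for $a = 0$.}}
\end{equation}

For curves, this is the Albert-Brauer-Hasse-Noether Theorem. For surfaces, see \cite{CTSS} and \cite{Ka86}. Colliot-Th\'el\`ene \cite{CT} and Suwa \cite{Su} treated $a \le 3$ with divisible coefficients, and Jannsen and Saito \cite{JS} treated $a \le 4$ for projective $X$. Jannsen \cite{Ja} and Jannsen and Saito \cite{JS} deduced the statement in all degrees from resolution of singularities. Kerz and Saito \cite{KS12} proved it for $n$ prime to $p$, using Gabber's alterations of degree prime to a given $\ell \ne p$. As far as we know, the case where $p$ divides $n$ and $a \ge 5$ has remained open; see \cite[\S2]{DP} for a recent conditional use of it. We prove:

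\begin{thm}\label{MT}
Conjecture \eqref{conj} holds for every $n$ and in every dimension.
\end{thm}

This is a consequence of a statement about all varieties. Write $X^\an$ for the Berkovich space of $X$. It is a locally compact space whose points are the absolute values on the residue fields of $X$.

\begin{thm}\label{comp.thm}
For every separated scheme $X$ of finite type over $\F_p$ and all $a$ and $n$, the group $\KH_a(X, \Z/n)$ is finite and is dual to the topological cohomology group with compact support $H^a_c(X^\an, \Z/n)$.
\end{thm}

Our results are related to the paper \cite{GS} of Garibaldi and Saltman. They tell cohomology classes apart by their ramification at the valuations of a field, with no model chosen and with bad residue characteristic allowed, and they call a field \emph{transparent} when this works for the $2$-torsion in its Brauer group. We also test classes against all valuations, and we use the topology of the set of valuations in place of a smooth model. It follows that every finitely generated field of characteristic $p$ has the analogous property in top degree (Corollary \ref{transparent.cor}). Their argument then gives a theorem on Pfister forms with the same splitting fields (Theorem \ref{pf.thm}).

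Several ideas are borrowed. The combination of weights with the removal of an ample divisor comes from \cite{CT}, \cite{Su}, \cite{Ja}, and \cite{JS}. Theorem \ref{comp.thm} is modeled on the comparison of Kato homology with weight homology, known with resolution or away from $p$; see \cite{Ja} and \cite{KeS}. Berkovich \cite{Be00} related $X^\an$ to the weight zero part of rational \'etale cohomology. Kerz and Saito \cite{KS13} used the Hasse principle to study quotient singularities, and an approach to those singularities through Berkovich spaces is, to our knowledge, due to Thuillier. We argue in the direction opposite to \cite{KS13}. The main new step is in \S\ref{good.sec}, where an invariant hyperplane section lets us descend through a Galois alteration without dividing by its degree. We do not address Kato's conjectures in mixed characteristic.

\subsection*{Notation}
Schemes are separated and of finite type over the base, which is $\F_p$ unless another is named. For $n = mp^r$ with $m$ prime to $p$, we put $\Z/n(a) := \mu_m^{\ot a} \oplus W_r\Omega^a_{\log}[-a]$. We fix a prime $\ell$, which \emph{may equal $p$}, and write $M^\vee$ for the Pontryagin dual of a finitely generated $\Z_\ell$-module $M$. Cohomology of a topological space means sheaf cohomology.

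\section{An example}

\begin{eg}
Smoothness cannot be dropped from \eqref{conj}. Let $X$ consist of two projective lines glued at $0$ and at $\infty$. An element of $\KH_1(X, \Z/n)$ is a pair of $n$-torsion Brauer classes over $\F_p(t)$ that ramify only at $0$ and $\infty$ and whose invariants cancel at both points. The invariants must be $(u, -u)$ and $(-u, u)$, so $\KH_1(X, \Z/n) = \Z/n$.

The space $X^\an$ is a union of two trees that meet in two points. It has the cohomology of a circle, in agreement with Theorem \ref{comp.thm}.
\end{eg}

The usual way to avoid resolution of singularities is to restrict a class to a finite extension of the function field $K$. This can lose all information at $p$. Indeed, $H^{d+1}(K, \Z/p(d))$ is generated by symbols, and for $d \ge 1$ these all die in $K^{1/p}$. The space of valuations, on the other hand, does not notice a purely inseparable extension.

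\section{Spaces of valuations}\label{spaces.sec}

Let $E$ be a field that is complete for a nonarchimedean absolute value, possibly the trivial one. For an $E$-scheme $X$, a point $x$ of $X^\an$ is a point of $X$ together with an absolute value on its residue field extending that of $E$. The completed residue field is $\cH(x)$. If $X = \Spec R$, then $X^\an$ is the set of multiplicative seminorms on $R$ extending the absolute value of $E$, with the topology of pointwise convergence.

The space $X^\an$ is locally compact and Hausdorff. Open immersions, closed immersions, and proper morphisms induce maps of the same kind, and the fiber of $X^\an \ra B^\an$ over $b$ is $(X \times_B \cH(b))^\an$; see \cite[\S\S3.4, 3.5]{Be90}. A finite universal homeomorphism induces a homeomorphism. If a finite group $G$ acts on a quasi-projective $X$, then $(X/G)^\an = X^\an/G$. The last two facts hold because the extensions of an absolute value to a normal field extension are conjugate.

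Let $\mathcal{X}$ be a scheme over the valuation ring of $E$. We write $\mathcal{X}^\beth$ for the compact set of those $x \in (\mathcal{X}_E)^\an$ such that $\Spec \cH(x) \ra \mathcal{X}$ extends to the valuation ring of $\cH(x)$. It is all of $(\mathcal{X}_E)^\an$ when $\mathcal{X}$ is proper. If $E$ is trivially valued, as finite fields are, then $\mathcal{X}$ is simply an $E$-scheme and is its own special fiber.

We quote three theorems.

\begin{thm}[Berkovich {\cite[Th.~5.2]{Be99}}; see also \cite{Th}]\label{berk}
If $\mathcal{X}$ is smooth over the valuation ring of $E$ and its special fiber is nonempty and connected, then $\mathcal{X}^\beth$ is contractible.
\end{thm}

Call a compact Hausdorff space \emph{acyclic} if it has the $\F_\ell$-cohomology of a point. Call a proper scheme $X$ acyclic if $X^\an$ is.

\begin{thm}[Smith, Floyd; see {\cite[\S III.7]{Br}}]\label{floyd}
The quotient of an acyclic compact Hausdorff space $C$ by a finite group $G$ is acyclic.
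\end{thm}

The order of $G$ may be divisible by $\ell$ here. (For $G$ of order $\ell$, the fixed set $C^G$ is acyclic, and the Smith-Floyd inequality gives $H^*(C/G, C^G; \F_\ell) = 0$. Induction handles $\ell$-groups, and the transfer from a Sylow subgroup handles the rest.)

\begin{thm}[de Jong {\cite[Th.~7.3]{dJ96}, \cite[Th.~5.13]{dJ97}}]\label{dejong}
Let $X$ be an integral projective scheme over a perfect field, and let $U \subseteq X$ be open and dense. There are a smooth connected projective scheme $S$, a finite group $G$ acting on $S$, and a $G$-invariant surjection $S \ra X$ such that:
\begin{enumerate}
\item the function field of $S/G$ is finite and purely inseparable over that of $X$; and
\item the preimage of $X \setminus U$ lies in a strict normal crossings divisor $Y_1 \cup \cdots \cup Y_m$, where each $Y_j$ is smooth, $G$-stable, and possibly disconnected.
\end{enumerate}
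\end{thm}

A \emph{standard quotient} is a finite disjoint union of schemes $S/G$, with $S$ smooth, connected, and projective and with $G$ finite. Over a trivially valued field, its connected components are acyclic by Theorems \ref{berk} and \ref{floyd}. Theorem \ref{dejong} shows, for each scheme $X$ over a perfect field:
\begin{equation}\label{devissage}
\parbox{4.1in}{There are a standard quotient $Q$, dense open subschemes $Q_0 \subseteq Q$ and $X_0 \subseteq X$, and a finite universal homeomorphism $Q_0 \ra X_0$.}
\end{equation}

For a scheme $X$ over $\F_p$, put
\[
T^i(X, \Z/\ell^r) := H^i_c(X^\an, \Z/\ell^r).
\]
These groups admit pullback along proper morphisms and extension by zero along open immersions. Each closed $Z \subseteq X$ gives an exact sequence
\begin{equation}\label{loc}
\cdots \ra T^i(X \setminus Z) \ra T^i(X) \ra T^i(Z) \ra T^{i+1}(X \setminus Z) \ra \cdots
\end{equation}
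with coefficients $\Z/\ell^r$.

\begin{lem}\label{finite.lem}
The group $T^i(X, \Z/\ell^r)$ is finite, and it is zero for $i > \dim X$.
\end{lem}

\begin{proof}
Both claims hold for standard quotients. By induction on the dimension, they hold for $Q \setminus Q_0$ and $X \setminus X_0$ in \eqref{devissage}. Sequence \eqref{loc} gives them for $Q_0$, hence for $X_0$, and then for $X$.
\end{proof}

\emph{From now on, omitted coefficients mean the inverse limit over $r$.} Thus $T^i(X)$ is a finitely generated $\Z_\ell$-module. By finiteness, the sequence \eqref{loc} and the coefficient sequences remain exact in the limit. The same remarks apply to \'etale cohomology with compact support, which we denote by $H^i_c(X)$.

\section{\'Etale cohomology}

The following is Poincar\'e duality when $\ell \ne p$ and is Moser's theorem \cite{Mo} when $\ell = p$. The assertion about differentials is due to Jannsen, Saito, and Sato \cite{JSS}; compare \cite[\S2]{JS}.

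\begin{thm}\label{duality}
For $U$ smooth of pure dimension $d$, there are isomorphisms
\[
H^{2d+1-i}(U, \Z/\ell^r(d)) \cong H^i_c(U, \Z/\ell^r)^\vee,
\]
compatible with shrinking $U$ and with changing $r$. Hence, for every scheme $X$ and every $x \in X_{(a)}$,
\[
H^{a+1}(\kappa(x), \Z/\ell^r(a)) \cong \varinjlim\nolimits_U H^a_c(U, \Z/\ell^r)^\vee,
\]
where $U$ runs over the dense open subsets of the closure of $x$. Up to the signs of the differentials, this identifies $\KC(X, \Z/\ell^r)$ with the row $E^1_{*,0}$ of the niveau spectral sequence of the homology theory $H^*_c(-, \Z/\ell^r)^\vee$.
\end{thm}

\begin{lem}\label{affine.lem}
If $U$ is smooth and affine of pure dimension $d$, then $H^i_c(U, \F_\ell) = 0$ for $i < d$. Consequently $H^i_c(U) = 0$ for $i < d$, and $H^d_c(U)$ is torsion-free.
\end{lem}

\begin{proof}
By duality, we must see that $H^j(U, \Z/\ell(d)) = 0$ for $j > d+1$. For $\ell \ne p$, this follows from Artin's vanishing theorem. For $\ell = p$, it follows from the exact sequence $0 \ra \Omega^d_{\log} \ra \Omega^d \xrightarrow{1-C} \Omega^d \ra 0$, where $C$ is the Cartier operator, because $U$ is affine.
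\end{proof}

There is a natural map from the topological cohomology of $X^\an$ to its \'etale cohomology. With compact support, the latter agrees with the \'etale cohomology of $X$ for all torsion coefficients \cite[\S7.1]{Be93}. So we have maps
\[
c \colon T^i(X, \Z/\ell^r) \ra H^i_c(X, \Z/\ell^r) \quad\text{and}\quad c \colon T^i(X) \ra H^i_c(X).
\]
They commute with proper pullback, extension by zero, and connecting maps. The next lemma is a variant of a result in \cite{Be00}.

\begin{lem}\label{weights.lem}
For every scheme $X$, the map $c \colon T^i(X) \ot \Q \ra H^i_c(X) \ot \Q$ is injective. It is bijective if $T^{i-1}(X) \ot \Q = 0$.
\end{lem}

\begin{proof}
Put $\bar{X} := X \times \bar{\F}_p$. Let $P^i(X)$ be the generalized eigenspace of the Frobenius $F$ on $H^i_c(\bar{X}, \Q_\ell)$ for the eigenvalue $1$. We claim that $T^i(X) \ot \Q \ra P^i(X)$ is bijective. Both sides have localization sequences. By \eqref{devissage}, the five lemma, and induction on the dimension, we may therefore suppose that $X = S/G$ is a connected standard quotient.

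For $i = 0$, both sides consist of the constants. For $i > 0$, the source is zero. The target lies in $H^i(\bar{S}, \Q_\ell)$, where all eigenvalues of $F$ have weight $i$, so it is zero as well. The statement about weights is Deligne's theorem \cite{De} if $\ell \ne p$. If $\ell = p$, these eigenvalues occur in the $i$-th crystalline cohomology \cite[\S II.5]{Il}, and \cite{KM} applies. This proves the claim.

In particular, $F$ acts trivially on $P^i(X)$. The Hochschild-Serre spectral sequence now gives an exact sequence
\[
0 \ra P^{i-1}(X) \ra H^i_c(X) \ot \Q \ra P^i(X) \ra 0,
\]
and the lemma follows.
\end{proof}

\section{Moving valuations}

The map $S/G \ra X$ in Theorem \ref{dejong} may have positive-dimensional fibers over $U$. We show here that this causes no loss when $U$ is smooth and small enough. The tool is a perturbation in the manner of Krasner's Lemma (compare \cite[Lemma 3.1]{GS}), which moves all points of $U^\an$ simultaneously to absolute values on the function field. Homotopies of this kind appear in \cite{Be99}, and under the name ``inflation'' in \cite{HL}.

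\begin{prop}\label{move.prop}
Let $U$ be affine and \'etale over $\A^d$. Let $\pi \colon \Ut \ra U$ be a proper morphism that is a finite universal homeomorphism over a dense open subset $U_0$. Then:
\begin{enumerate}
\item $\pi^* \colon T^i(U, \Lambda) \ra T^i(\Ut, \Lambda)$ is injective for all $i$, for $\Lambda = \Z/\ell^r$ and for $\Lambda = \Z_\ell$; and
\item $\pi^* \colon H^d_c(U) \ra H^d_c(\Ut) \ot \Q$ is injective.
\end{enumerate}
\end{prop}

\begin{proof}
Write $U = \Spec R$, and let $\varphi \colon U \ra \A^d$ be \'etale. The morphism
\[
q \colon U \times U \ra U \times \A^d, \qquad (x, y) \mapsto (x, \varphi(y) - \varphi(x)),
\]
is \'etale and carries the diagonal isomorphically onto the zero section. At points of the diagonal it preserves completed residue fields, so $q^\an$ is a local homeomorphism there \cite[Th.~3.4.1]{Be93}.

The open set on which $q^\an$ is a local homeomorphism defines a sheaf of sets on $(U \times \A^d)^\an$. This space is metrizable because $R$ is countable. The diagonal is a section of the sheaf over the zero section, so it extends to a continuous section $s$ of $q^\an$ over an open neighborhood of the zero section \cite[II.3.3.1]{Go}.

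For $x \in U^\an$ and a real number $u \ge 0$, let $\sigma(x, u) \in (U \times \A^d)^\an$ be the seminorm
\[
\textstyle\sum_I a_I t^I \mapsto \max_I |a_I(x)|\, u^{|I|}
\]
on $R[t_1, \ldots, t_d]$. The map $\sigma$ is continuous, and $\sigma(-, 0)$ is the zero section. Hence
\[
g(x, u) := \mathrm{pr}_2\bigl(s(\sigma(x, u))\bigr) \in U^\an
\]
is defined and continuous near $U^\an \times \{0\}$, and $g(x, 0) = x$.

Suppose that $u > 0$, and let $f$ be a nonzero polynomial over $\F_p$ in $d$ variables. The value of $g(x, u)$ on $f(\varphi)$ is the Gauss norm of radius $u$ of the nonzero polynomial $f(\varphi(x) + t) \in \cH(x)[t]$, so it is positive. Therefore $g(x, u)$ lies over the generic point of $\A^d$, hence over a generic point of $U$, and it belongs to $U_0^\an$.

Let $\rho(x)$ be the maximum of the values of $x$ on a finite set of generators of $R$. The function $\rho$ is continuous and proper. Choose a continuous function $\varepsilon > 0$ on $U^\an$ such that $g(x, u)$ is defined and $|\rho(g(x,u)) - \rho(x)| < 1$ whenever $0 \le u \le \varepsilon(x)$. Then $(x, \tau) \mapsto g(x, \tau \varepsilon(x))$ is a proper homotopy from the identity to a map $h$ with values in $U_0^\an$.

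Since $\pi^\an$ is a homeomorphism over $U_0^\an$, we have $h = \pi^\an \circ \tilde{h}$ for a continuous map $\tilde{h} \colon U^\an \ra \Ut^\an$. It is proper because $h$ is. On cohomology with compact support, $\tilde{h}^* \pi^* = h^*$ is the identity. This proves (1).

By Lemmas \ref{affine.lem} and \ref{weights.lem}, the group $H^d_c(U)$ is torsion-free, $T^{d-1}(U) \ot \Q$ is zero, and $c$ identifies $T^d(U) \ot \Q$ with $H^d_c(U) \ot \Q$. The composite
\[
T^d(U) \ot \Q \ra T^d(\Ut) \ot \Q \ra H^d_c(\Ut) \ot \Q
\]
is injective by (1) and Lemma \ref{weights.lem}. This proves (2).
\end{proof}

\section{Hyperplane sections}

We will cut $S/G$ by a hyperplane. In characteristic $p$, the preimage in $S$ of a general hyperplane section can be singular. The following substitute for Bertini's Theorem is enough for us.

\begin{prop}\label{bertini}
Let $k$ be a finite field, let $S$ be a smooth projective $k$-scheme of pure dimension at least $2$, and let $f \colon S \ra \PP^N_k$ be finite. There is a dense open subset $B_0$ of the dual projective space $B$ with the following property. For every finite extension $k'/k$, every $H \in B_0(k')$, and every connected component $S'$ of $S_{k'}$, the scheme $S' \cap f^{-1}(H)$ is acyclic.
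\end{prop}

The generic hyperplane section is regular, and we pass from it to the closed ones by a constructibility lemma. Say that a morphism of schemes $M \ra B$ is \emph{steady} if, for every base change $g \colon M \times_B B' \ra B'$, the sheaves $R^i g^\an_! \F_\ell$ are locally constant with finite stalks on $B'^\beth$. The stalk at $b$ is the cohomology with compact support of the fiber over $b$.

\begin{lem}\label{steady.lem}
Let $M \ra B$ be a morphism of schemes, with $B$ integral. There is a dominant, generically finite morphism $B' \ra B$, with $B'$ smooth and connected, such that $M \times_B B' \ra B'$ is steady.
\end{lem}

\begin{proof}
Steadiness is preserved by base change and is insensitive to finite universal homeomorphisms over $B$. If $Z \subseteq M$ is closed and two of $M$, $Z$, and $M \setminus Z$ are steady, then so is the third. This is because finite locally constant sheaves are closed under kernels, cokernels, and extensions.

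Next, let $\mathcal{S} \ra B$ be smooth and projective with geometrically connected fibers, and let a finite group $G$ act on $\mathcal{S}$ over $B$. We claim that $\mathcal{S}/G \ra B$ is steady. The formation of the quotient commutes with base change up to a finite universal homeomorphism, so the fiber over $b \in B'^\beth$ is $(\mathcal{S}_{\cH(b)})^\an / G$. By the definition of $B'^\beth$, the variety $\mathcal{S}_{\cH(b)}$ has a smooth proper model with connected special fiber. So the fiber is acyclic by Theorems \ref{berk} and \ref{floyd}. Hence $\F_\ell \ra Rg^\an_* \F_\ell$ is an isomorphism on $B'^\beth$, which proves the claim.

We now induct on the dimension of the generic fiber of $M$. If that fiber is empty, it suffices to shrink $B$. Otherwise, apply \eqref{devissage} to the geometric generic fiber and spread the resulting data out over some $B'$. We obtain a finite universal homeomorphism $Q_0 \ra M_0$ between open subschemes of $Q$ and of $M \times_B B'$, where $Q$ is a disjoint union of quotients as in the previous paragraph. The complements of $Q_0$ and $M_0$ have generic fibers of smaller dimension, so both are steady after a further base change of the allowed kind. Then $Q_0$, $M_0$, and $M \times_B B'$ are steady. Finally, shrink $B'$ to make it smooth.
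\end{proof}

\begin{proof}[Proof of Proposition \ref{bertini}]
Suppose first that $S$ is geometrically connected. Let $M \subseteq S \times B$ consist of the pairs $(s, H)$ with $f(s) \in H$. It is a projective bundle over $S$, so it is smooth over $k$. The geometric fibers of the proper morphism $M \ra B$ are nonempty and connected \cite[III.7.9]{Ha}.

\emph{Step 1: $M_L$ is acyclic for every finite extension $L$ of $k(B)$, where $L$ is trivially valued.} A purely inseparable extension does not change the space, so we may assume that $L/k(B)$ is separable. Then $L$ is the function field of a connected \'etale $B$-scheme $B_1$. For each dense open $O \subseteq B_1$, the scheme $M_O := M \times_B O$ is smooth over $k$ and connected. So $M_O^\beth$ is contractible by Theorem \ref{berk}.

By the valuative criterion, $M_O^\beth$ is the preimage of $O^\beth$. The intersection of all the $O^\beth$ is a single point, the trivial absolute value on $L$. Thus $(M_L)^\an$ is a filtered intersection of acyclic compact sets, and it is acyclic by the continuity of cohomology.

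\emph{Step 2: specialization.} Choose $B' \ra B$ as in Lemma \ref{steady.lem}, and let $B_0$ be a dense open subset of $B$ contained in its image. Given $H \in B_0(k')$, lift it to a point of $B'$ with values in a finite extension $k''$ of $k'$. This gives a $k''$-rational point $b$ on a connected component $B''$ of $B' \times_k k''$.

The space $B''^\beth$ is connected by Theorem \ref{berk}. It contains both $b$ and the trivial absolute value on the function field of $B''$. By steadiness and Step 1, the fiber over $b$ is acyclic. That fiber is $f^{-1}(H) \times_{k'} k''$. Dividing by $\Gal(k''/k')$ and applying Theorem \ref{floyd}, we find that $f^{-1}(H)$ is acyclic.

For general $S$, choose a finite extension $k_1/k$ over which all components of $S$ are geometrically connected. Intersect the open sets obtained for these components, together with their Galois conjugates, to obtain $B_0$ over $k$. Given $k'$, $H$, and $S'$, let $S''$ be a component of $S' \times_{k'} k'k_1$. Then $S' \cap f^{-1}(H)$ is the quotient of the acyclic scheme $S'' \cap f^{-1}(H)$ by the stabilizer of $S''$ in $\Gal(k'k_1/k')$, so it is acyclic.
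\end{proof}

\section{Good open sets}\label{good.sec}

Fix a finite group $G$. For a quasi-projective scheme $Z$ with an action of $G$, put
\[
T^i_G(Z) := H^i_c(Z^\an/G, \F_\ell) = T^i(Z/G, \F_\ell).
\]
Pulling back to $Z$ and applying $c$ gives a map
\[
\gamma \colon T^i_G(Z) \ra H^i_c(Z, \F_\ell).
\]
It is compatible with the localization sequences of $G$-stable closed subsets. Note that the source is computed on the quotient and the target on $Z$ itself. We never need the mod $\ell$ \'etale cohomology of a singular quotient.

\begin{defn}
We call $Z$ \emph{$e$-good} if $T^i_G(Z)$ and $H^i_c(Z, \F_\ell)$ vanish for $i < e$, and $\gamma$ is injective for $i = e$.
\end{defn}

\begin{lem}\label{good.lem}
If $Z$ is $e$-good and $Z_1 \subseteq Z$ is closed, $G$-stable, and $(e-1)$-good, then $Z \setminus Z_1$ is $e$-good.
\end{lem}

\begin{proof}
The localization sequences give the vanishing. They also show that
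\[
0 \ra T^{e-1}_G(Z_1) \ra T^e_G(Z \setminus Z_1) \ra T^e_G(Z)
\]
is exact, and likewise for $H^*_c(-, \F_\ell)$. Since $\gamma$ is injective on the outer terms, it is injective on the middle one.
\end{proof}

\begin{lem}\label{good.base}
Let $G$ act on a smooth projective scheme $S$ of pure dimension $e$. Let $D \subset S$ be a $G$-stable closed subset that contains no component of $S$ and has affine complement. If $e \ge 2$, assume that $D$ meets each component of $S$ in an acyclic scheme. Then $S \setminus D$ is $e$-good.
\end{lem}

\begin{proof}
The \'etale vanishing is Lemma \ref{affine.lem}. Each component of $S^\an/G$ is the quotient of a component of $S^\an$ by its stabilizer, so it is acyclic. Hence $T^i_G(S) = 0$ for $i > 0$, and $T^0_G(S)$ is the group of $G$-invariant functions $\pi_0(S) \ra \F_\ell$.

If $e = 0$, then $D$ is empty and $\gamma$ is the inclusion of the invariant functions into all functions.

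If $e \ge 2$, the same description applies to $D$, by Theorem \ref{floyd}. So $T^*_G(S) \ra T^*_G(D)$ is bijective, and $T^i_G(S \setminus D) = 0$ for \emph{all} $i$.

If $e = 1$, then $D$ is finite and $D \ra \pi_0(S)$ is onto. Thus $T^0_G(S \setminus D) = 0$. In degree $1$, the map $\gamma$ is
\[
(\F_\ell^D)^G \big/ (\F_\ell^{\pi_0(S)})^G \ra \F_\ell^D \big/ \F_\ell^{\pi_0(S)} \subseteq H^1_c(S \setminus D, \F_\ell).
\]
If an invariant function on $D$ factors through $\pi_0(S)$, then the resulting function on $\pi_0(S)$ is invariant. So $\gamma$ is injective.
\end{proof}

\begin{prop}\label{good.prop}
Let $S$, $G$, and $Y_1, \ldots, Y_m$ be as in Theorem \ref{dejong}, over $\F_p$, and put $d := \dim S$. There are a finite field $k$ of degree prime to $\ell$ over $\F_p$ and a dense open subset $V$ of $(S/G)_k$, disjoint from the images of the $Y_j$, such that:
\begin{enumerate}
\item $T^i(V, \Z/\ell^r) = 0$ for all $i < d$ and all $r$; and
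\item $c$ induces an isomorphism $T^d(V) \ra H^d_c(V)/\mathrm{torsion}$.
\end{enumerate}
\end{prop}

\begin{proof}
For $I \subseteq \{1, \ldots, m\}$, put $Y_I := \bigcap_{i \in I} Y_i$, with $Y_\emptyset := S$. Each $Y_I$ is $G$-stable and smooth, and is empty or of pure dimension $d - |I|$. Embed $S/G$ in $\PP^N$. This gives a finite $G$-invariant morphism $f \colon S \ra \PP^N$.

There is a dense open set of hyperplanes that contain the image of no geometric component of any $Y_I$ and that satisfy the conclusion of Proposition \ref{bertini} for each $Y_I$ of dimension at least $2$. This set has points over every sufficiently large finite field. Choose such a point $H$ over a field $k$ of degree prime to $\ell$. Extend scalars to $k$, keeping the same notation, and put $D := f^{-1}(H)$.

For disjoint sets of indices $I$ and $J$, put
\[
Z(I, J) := Y_I \setminus \Bigl( D \cup \bigcup\nolimits_{j \in J} Y_j \Bigr).
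\]
We claim that $Z(I, J)$ is $(d - |I|)$-good. For $J = \emptyset$, this is Lemma \ref{good.base}. The general case follows by induction on $|J|$ from Lemma \ref{good.lem}, because
\[
Z(I, J \cup \{j\}) = Z(I, J) \setminus Z(I \cup \{j\}, J).
\]
In particular, $V' := Z(\emptyset, \{1, \ldots, m\})$ is $d$-good. Put $V := V'/G$. Then (1) holds for $r = 1$, and so for all $r$.

By (1), the module $M := T^d(V)$ is free and $T^{d-1}(V) = 0$. By Lemma \ref{weights.lem}, the free module $M' := H^d_c(V)/\mathrm{torsion}$ has the same rank as $M$. So it suffices to prove that $M/\ell M \ra M'/\ell M'$ is injective.

Since $H^{d-1}_c(V', \F_\ell) = 0$, the group $H^d_c(V')$ is torsion-free. Therefore pullback to $V'$ factors through $M'$. Suppose that $\xi \in M$ has image in $\ell M'$. Then its image in $H^d_c(V', \F_\ell)$ is zero. Because $V'$ is $d$-good, the reduction of $\xi$ in $T^d(V, \F_\ell)$ is zero, that is, $\xi$ lies in $\ell M$.
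\end{proof}

\section{Proof of the main theorems}

We first transport Proposition \ref{good.prop} from $S/G$ to a given variety.

\begin{prop}\label{shrink.prop}
Let $U$ be integral, affine, and \'etale over $\A^d$, with $d \ge 1$. There is a dense open subset $U_0 \subseteq U$ such that extension by zero from $U_0$ to $U$:
\begin{enumerate}
\item kills $T^i(U_0, \Z/\ell^r)$ for all $i < d$ and all $r$;
\item kills the kernel of $c \colon T^d(U_0) \ra H^d_c(U_0)$; and
\item maps $H^d_c(U_0)$ into $c(T^d(U))$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem \ref{dejong} to a projective closure $X$ of $U$, and choose $k$ and $V$ as in Proposition \ref{good.prop}.

It suffices to prove the assertions for $U_k$. Indeed, they persist when $U_0$ shrinks, so we may take the open subset of $U_k$ to be stable under $\Gamma := \Gal(k/\F_p)$. As $|\Gamma|$ is prime to $\ell$, both cohomology theories over $\F_p$ are the $\Gamma$-invariants of those over $k$. Then (1) and (2) descend at once, and (3) descends by averaging. So we replace $U$, $X$, and $S$ by their extensions to $k$.

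Let $\pi \colon \Ut \ra U$ be the restriction of $S/G \ra X$. It is proper, and $V$ is a dense open subset of $\Ut$. Choose a dense open $U_0 \subseteq U$ over which $\pi$ is a finite universal homeomorphism and whose preimage lies in $V$. In both theories, we identify the cohomology of $U_0$ with that of its preimage. Extension by zero to $U$ followed by $\pi^*$ then equals extension by zero to $V$ followed by extension by zero to $\Ut$.

A class as in (1) or (2) has image zero in the cohomology of $V$, by Proposition \ref{good.prop}. So its extension by zero to $U$ is killed by $\pi^*$, and is zero by Proposition \ref{move.prop}(1).

For (3), let $\eta \in H^d_c(U_0)$. Modulo torsion, its image in $H^d_c(V)$ comes from $T^d(V)$, by Proposition \ref{good.prop}(2). The map $T^d(U_0) \ra T^d(V)$ is onto, by \eqref{loc} and Lemma \ref{finite.lem}. So there is a $\xi \in T^d(U_0)$ such that $\eta - c(\xi)$ has torsion image in $H^d_c(V)$, hence also in $H^d_c(\Ut)$. By Proposition \ref{move.prop}(2), the image of $\eta - c(\xi)$ in $H^d_c(U)$ is zero.
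\end{proof}

\begin{proof}[Proof of Theorem \ref{comp.thm}]
We may assume that $n = \ell^r$. Let $K$ be a finitely generated field of transcendence degree $d$ over $\F_p$. For $\Lambda = \Z/\ell^r$ or $\Z_\ell$, put
\[
A(K, \Lambda) := \varinjlim\nolimits_U H^d_c(U, \Lambda)^\vee \quad\text{and}\quad B_i(K, \Lambda) := \varinjlim\nolimits_U T^i(U, \Lambda)^\vee,
\]
where $U$ runs over the dense open subsets of an integral scheme with function field $K$. We claim:
\begin{equation}\label{claim}
\parbox{4.1in}{$B_i(K, \Z/\ell^r) = 0$ for $i \ne d$, and $c^\vee \colon A(K, \Z/\ell^r) \ra B_d(K, \Z/\ell^r)$ is bijective.}
\end{equation}
This is clear for $d = 0$, so let $d \ge 1$. The sets $U$ as in Proposition \ref{shrink.prop} are cofinal. The vanishing follows from part (1) of that proposition and from Lemma \ref{finite.lem}.

Consider $c^\vee$ for $\Lambda = \Z_\ell$. A character of $T^d(U)$ gives a character of $T^d(U_0)$ that kills the kernel of $c$, by part (2). It therefore extends to $H^d_c(U_0)$. So $c^\vee$ is surjective.

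Next, let $\alpha$ be a character of $H^d_c(U)$ whose image in $B_d(K, \Z_\ell)$ is zero. For every dense open $U_1 \subseteq U$, the map $T^d(U_1) \ra T^d(U)$ is onto. Hence $\alpha$ kills $c(T^d(U))$. By part (3), it kills the image of $H^d_c(U_0)$. So $c^\vee$ is injective.

To return to finite coefficients, take $\ell^r$-torsion. As $T^{d+1}(U) = 0$, we have $T^d(U, \Z/\ell^r) = T^d(U)/\ell^r$. So $B_d(K, \Z/\ell^r)$ is the $\ell^r$-torsion in $B_d(K, \Z_\ell)$. By Theorem \ref{duality}, the corresponding assertion for $A$ says that $H^{d+1}(K, \Z/\ell^r(d))$ is the $\ell^r$-torsion in $H^{d+1}(K, \Q_\ell/\Z_\ell(d))$. This holds because $H^d(K, \Q_\ell/\Z_\ell(d))$ is divisible: it equals $K^M_d(K) \ot \Q_\ell/\Z_\ell$, by Bloch, Gabber, and Kato \cite[\S2]{BK} for $\ell = p$ and by Rost and Voevodsky \cite{Vo} for $\ell \ne p$. This proves \eqref{claim}.

Now $c^\vee$ is a morphism from the homology theory $H^*_c(-, \Z/\ell^r)^\vee$ to the homology theory $T^*(-, \Z/\ell^r)^\vee$. It induces a morphism of their niveau spectral sequences \cite[\S3]{BO}. The second of these is
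\[
E^1_{a,b} = \bigoplus_{x \in X_{(a)}} B_{a+b}(\kappa(x), \Z/\ell^r) \ \Longrightarrow\ T^{a+b}(X, \Z/\ell^r)^\vee.
\]
By \eqref{claim}, it is concentrated in the row $b = 0$. By \eqref{claim} and Theorem \ref{duality}, that row is isomorphic to $\KC(X, \Z/\ell^r)$. Hence $\KH_a(X, \Z/\ell^r) \cong T^a(X, \Z/\ell^r)^\vee$, and this group is finite by Lemma \ref{finite.lem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT}]
If $X$ is smooth, proper, and connected, then $X^\an = X^\beth$ is contractible by Theorem \ref{berk}. Apply Theorem \ref{comp.thm}.
\end{proof}

\section{Function fields and zero-cycles}

A function field is not known to have a smooth proper model, so Theorem \ref{MT} alone does not give a local-global principle for fields. Theorem \ref{comp.thm} does.

\begin{cor}\label{transparent.cor}
Let $K$ be a finitely generated field of transcendence degree $d \ge 1$ over $\F_p$. It has a normal projective model $X$ such that $\KH_a(X, \Z/n) = 0$ for all $a > 0$ and all $n$. In particular, every nonzero class in $H^{d+1}(K, \Z/n(d))$ has nonzero residue at some prime divisor of $X$.
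\end{cor}

\begin{proof}
Theorem \ref{dejong} gives a connected standard quotient $Q$ whose function field lies between $K$ and $K^{1/q}$, for some power $q$ of $p$. Let $X$ be the normalization of $Q$ in $K^{1/q}$. Then $X \ra Q$ is a finite universal homeomorphism, so $X$ is acyclic for every $\ell$. The field $K^{1/q}$ is isomorphic to $K$, and Theorem \ref{comp.thm} applies.
\end{proof}

The next corollary was proved in \cite{KS12} for $n$ prime to $p$.

\begin{cor}
Let $X$ be smooth and quasi-projective of pure dimension $d$ over a finite field. For all $a \ge 0$ and $n \ge 1$, the higher Chow group $\CH^d(X, a; \Z/n)$ is finite. If $X$ is projective, then the cycle map
\[
\CH^d(X, a; \Z/n) \ra H^{2d-a}(X, \Z/n(d))
\]
to \'etale cohomology is an isomorphism.
\end{cor}

\begin{proof}
By \cite[\S6]{JS} and \cite[\S9]{KS12}, the kernel of the cycle map is a quotient of $\KH_{a+2}(X, \Z/n)$, and its cokernel embeds in $\KH_{a+1}(X, \Z/n)$. The target is finite by Theorem \ref{duality}. Apply Theorems \ref{comp.thm} and \ref{MT}.
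\end{proof}

\section{Pfister forms in characteristic 2}

We close with an application in the spirit of \cite[Th.~9.1]{GS}. Over general fields of characteristic $2$, nonisomorphic Pfister forms can have the same quadratic splitting fields. For such examples, and for the case $d = 1$ of the next theorem, see \cite{CDL}.

\begin{thm}\label{pf.thm}
Let $K$ be a finitely generated field of transcendence degree $d \ge 1$ over $\F_2$. If two anisotropic quadratic $(d+1)$-fold Pfister forms over $K$ become hyperbolic over the same separable quadratic extensions, then they are isomorphic.
\end{thm}

\begin{proof}
Such a form is determined by its class in $H^{d+1}(K, \Z/2(d))$, and likewise over every finite extension of $K$ \cite{Ka82}. Suppose that the two classes $\alpha_1$ and $\alpha_2$ differ. Following \cite{GS}, we find a valuation at which they ramify differently, and use it to build a splitting field for just one of them.

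Apply Corollary \ref{transparent.cor} to $\alpha_1 - \alpha_2$, then to a nonzero residue of it, and so on, $d$ times in all. Composing the discrete valuations so obtained gives a valuation $v$ on $K$. Its value group is $\Z^d$, ordered lexicographically, and its residue field $\kappa$ is finite. The iterated residue map
\[
\partial_v \colon H^{d+1}(K, \Z/2(d)) \ra H^1(\kappa, \Z/2) = \Z/2
\]
separates $\alpha_1$ from $\alpha_2$. Say that $\partial_v \alpha_1 = 0$ and $\partial_v \alpha_2 \ne 0$.

Let $t_1, \ldots, t_d \in K$ lift the successive uniformizers. The squarefree monomials $t^I$ have distinct values modulo $2\Z^d$, and $[K : K^2] = 2^d$. So they form a basis of $K$ over $K^2$. Every element of $H^{d+1}(K, \Z/2(d))$ is therefore the class $[a]$ of a form $a\, \frac{dt_1}{t_1} \wedge \cdots \wedge \frac{dt_d}{t_d}$ with $a \in K$.

Write $a = \sum_I t^I a_I^2$. The terms with $I \ne \emptyset$ give exact forms, so $[a] = [a_\emptyset^2] = [a_\emptyset]$. Moreover, $2v(a_\emptyset) \ge v(a)$. There is no infinite sequence of negative elements $g_j \in \Z^d$ with $2g_{j+1} \ge g_j$: the first coordinate would eventually be zero, then the second, and so on. So we may write $\alpha_i = [a_i]$ with $v(a_i) \ge 0$. Then $\partial_v \alpha_i$ is the Artin-Schreier class of the residue $\bar{a}_i \in \kappa$.

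Let $L$ be generated over $K$ by a root of $y^2 + y = a_1$. It splits $\alpha_1$, and it is quadratic because $\alpha_1 \ne 0$. Since $\partial_v \alpha_1 = 0$, this equation has two distinct roots in $\kappa$. So $v$ has an extension $w$ to $L$ with the same value group and residue field. The iterated residue of $(\alpha_2)_L$ at $w$ is again the class of $\bar{a}_2$, which is nonzero. Thus $L$ does not split $\alpha_2$, a contradiction.
\end{proof}

\end{document}
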